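\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\na}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathcal W}
\newcommand{\mm}{\mathbf m}
\newcommand{\ee}{\mathbf e_3}
\newcommand{\ly}{\langle y\rangle}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up of the velocity for the planar nematic flow]{Finite time blow-up of the fluid velocity for the nematic liquid crystal flow in dimension two}
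\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nematic liquid crystal flow in $\R^2$ with the Oseen--Frank energy. For all positive elastic constants such that splay and twist differ, and for every coupling constant, we find an open set of smooth finite energy data for which the fluid velocity $v$ becomes unbounded at a finite time $T$. The rate is almost self-similar: $\int_t^T\|v(s)\|_{L^\infty}\,ds=(T-t)^{1/2+o(1)}$. The singularity of the fluid is produced by the interaction of a collapsing bubble with a logarithmic neck.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the nematic liquid crystal flow
\begin{equation}\label{LCF}
\begin{cases}
\pd_t v+v\cdot\na v+\na P=\Delta v-\epsilon_0\na\cdot S(u)&\mbox{ in }\R^2\times(0,T),\\
\na\cdot v=0&\mbox{ in }\R^2\times(0,T),\\
\pd_t u+v\cdot\na u=\tau(u)&\mbox{ in }\R^2\times(0,T),
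\end{cases}
\end{equation}
with $(v,u)|_{t=0}=(v_0,u_0)$. Here $v\in\R^2$ is the velocity, $P$ is the pressure, $u\in\mathbb S^2$ is the orientation field and $\epsilon_0>0$. The molecular field and the Ericksen stress are
\[
\tau(u)=\Pi_{u^\perp}\big(\pd_jW_{p_j}-W_u\big),\qquad S_{ij}(u)=\pd_iu\cdot W_{p_j}-W\delta_{ij},
\]
where $(\na\cdot S)_i=\pd_jS_{ij}$ and $W=W(u,\na u)$ is the Oseen--Frank density
\[
2W=k_1(\div u)^2+k_2(u\cdot\curl u)^2+k_3|u\times\curl u|^2+\min\{k_1,k_2\}\big(\tr(\na u)^2-(\div u)^2\big).
\]
The numbers $k_1,k_2,k_3>0$ are the splay, twist and bend constants. The last term is a null Lagrangian, and its coefficient does not affect the equations. For $k_1=k_2=k_3=1$ we have $2W=|\na u|^2$, and \eqref{LCF} is the simplification of the Ericksen--Leslie system \cite{Er,Le} proposed by Lin \cite{Lin}.

\medskip

The system couples the Navier--Stokes equation, which by itself is globally regular in the plane, to a generalization of the harmonic map heat flow, which is not. For the latter flow, Struwe \cite{St} built global solutions with finitely many singular points, and Chang, Ding and Ye \cite{CDY} showed that such points occur. Bubbles of size $(T-t)/|\log(T-t)|^2$ were predicted in \cite{BHK} and constructed by Rapha\"el and Schweyer \cite{RS} and by D\'avila, del Pino and Wei \cite{DPW}. For almost holomorphic initial maps, Song and Waldron \cite{SW} proved that the size is always $O(T-t)$ and that the limit map is H\"older continuous; see \cite{HLS} for recent refinements.

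\medskip

For \eqref{LCF} with equal constants, global weak solutions that are smooth outside finitely many times are due to Lin, Lin and Wang \cite{LLW} and Hong \cite{Ho}. Hong and Xin \cite{HX} treated general constants, and Leslie stresses were included in \cite{HLW,WW}. Singular solutions in three dimensions were found in \cite{HLLW}, and for a model with director inertia in \cite{CHX}. In the plane, with equal constants and small $\epsilon_0$, Lai, Lin, Wang, Wei and Zhou \cite{LLWWZ} constructed solutions whose orientation field blows up at prescribed points. They obtained only an upper bound for the velocity. They suggested that the elastic stress might make $v$ blow up too, and conjectured that $\|v(t)\|_{L^\infty}\sim|\log(T-t)|$ for their solutions. As far as we know, no solution of \eqref{LCF} with unbounded velocity has been found for any choice of the constants.

\medskip

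We show that the fluid does blow up as soon as $k_1\ne k_2$, and much faster than logarithmically. We use the following result of \cite[Theorem B and its proof]{HX}. If $v_0\in L^2$ is divergence-free and $u_0-n_0\in H^1$ for some $n_0\in\mathbb S^2$, then \eqref{LCF} has a solution that is smooth on $\R^2\times(0,T)$, with $0<T\le\infty$, such that
\[
(v,u-n_0)\in C([0,T);L^2\times H^1),\qquad \na v,\ \na^2u,\ \pd_tu\in L^2(\R^2\times(0,T'))\ \mbox{ for }T'<T.
\]
If $T<\infty$, then for some $\ve_*>0$ depending only on the coefficients,
\begin{equation}\label{conc}
\limsup_{t\to T}\,\sup_x\int_{B_R(x)}\big(|v|^2+|\na u|^2\big)\ge\ve_*\quad\mbox{ for all }R>0.
\end{equation}
Our arguments apply to any solution with these properties.

In polar coordinates $(\rho,\theta)$ define the bubble
\begin{equation}\label{defU}
U=(\sin\Theta(\rho)\,\mathbf t,\ \cos\Theta(\rho)),\qquad \rho\Theta'=-H(\Theta),\quad\Theta(1)=\tfrac\pi2 .
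\end{equation}
With $\nu(\vartheta)=\big(\cos^2\vartheta+k_3\sin^2\vartheta/\min\{k_1,k_2\}\big)^{1/2}$, we take $\mathbf t=e_\theta$ and $H=\nu\sin\vartheta$ if $k_1>k_2$, and we take $\mathbf t=e_\rho$ and $H=\nu^{-1}\sin\vartheta$ if $k_1<k_2$. In both cases $U(\infty)=\ee=(0,0,1)$. Put $U_{\la,\xi}=U((\cdot-\xi)/\la)$ and
\[
\|w\|_{\mathcal H}^2=\int_{\R^2}\big(|\na w|^2+\langle x\rangle^{-3}|w|^2\big)\,dx .
\]

\begin{theorem}\label{thm}
Let $k_1,k_2,k_3,\epsilon_0>0$ with $k_1\neq k_2$. There is $\delta>0$ with the following property. Let $(v_0,u_0)$ be smooth, with $\na\cdot v_0=0$ and $(v_0,u_0-n_0)\in L^2\times H^2$ for some $n_0\in\mathbb S^2$. Assume that for some $\mu\in(0,1)$,
\begin{equation}\label{hyp}
\|v_0\|_{L^2}+\|u_0-U\|_{\mathcal H}<\delta\mu,\qquad \inf_{|x|\ge1/\mu}|u_0(x)-U(x)|>\mu .
\end{equation}
Then $T<\infty$, and there is $q\in\R^2$ such that for every $\ve>0$ and all $t$ close enough to $T$,
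\begin{equation}\label{main}
(T-t)^{\frac12+\ve}\le\int_t^T\|v(s)\|_{L^\infty(B_{\sqrt{T-t}}(q))}\,ds\le\int_t^T\|v(s)\|_{L^\infty(\R^2)}\,ds\le C(T-t)^{\frac12}.
\end{equation}
In particular,
\[
\limsup_{t\to T}\,(T-t)^{\frac12-\ve}\|v(t)\|_{L^\infty}=\infty\quad\mbox{ for every }\ve>0 .
\]
Moreover $\|\na(u(t)-U_{\la(t),\xi(t)})\|_{L^2}\le C\delta\mu$, where $\xi(t)\to q$, $\la(t)\to0$ and
\[
\frac1{T-t}\int_t^T\la(s)\,ds=(T-t)^{\frac12+o(1)}\quad\mbox{ as }t\to T.
\]
The limit map $u(\cdot,T)$ is not H\"older continuous at $q$, with any exponent.
\end{theorem}

\begin{remark}\label{rmk}
~
\begin{itemize}
\item The conditions \eqref{hyp} are open in $L^2\times H^2$, so the blow-up of the velocity is stable. They are satisfied by data with $v_0=0$ and with $u_0$ constant outside a compact set; see Section \ref{sec-proof}. No symmetry is imposed, and $\epsilon_0$ is arbitrary.
\item The constants may be as close as we like to $k_1=k_2=k_3$. That case itself, for which the conjecture in \cite{LLWWZ} was stated, is not covered, because the mechanism below is absent there. We do not treat Leslie stresses or bounded domains.
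\end{itemize}
\end{remark}

When the constants are equal, a bubble can be rotated in the target at no cost. When $k_1\ne k_2$ this is no longer so, and the bubble has to point along $\ee$ at infinity. The second condition in \eqref{hyp} says that the surrounding field is tilted away from $\ee$. The two regions are then joined by a neck on which $u$ varies logarithmically. Shrinking the bubble lengthens the neck and lowers the energy, and this drives an almost self-similar collapse. A neck also drives the singularity in Topping's example \cite{To} for the harmonic map heat flow into a specially built target.

\medskip

The proof has three steps. First we show that the tilt survives at all small parabolic scales $r$, where it has size $r^{o(1)}$. Next we show that at these scales the horizontal part of $u$ solves a linear parabolic Lam\'e system with two point sources: a point force due to the neck, and a dipole due to the bubble. Finally we compute the force that their interaction exerts on the fluid. This force can be isolated by parity, and it is not a gradient. Hence the pressure cannot balance it and $v$ must be large.

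\medskip

Several tools are classical. The profiles \eqref{defU} are the escaped configurations of Cladis--Kl\'eman \cite{CK} and Meyer \cite{Me}, continued to the whole plane. We complete a square as Belavin and Polyakov did \cite{BP}, and we modulate the parameters in the usual way, as in \cite{RS}. The use of the Pohozaev identity on necks goes back to \cite{QT,LW}.

\medskip

Section \ref{sec-st} contains estimates for a single map close to a bubble. Section \ref{sec-SS} treats the Stokes system with the elastic force. Section \ref{sec-LCF} studies the flow and proves Theorem \ref{thm}. We assume $k_1>k_2$ until Section \ref{sec-proof}, where the changes for $k_1<k_2$ are given.

\bigskip
\noindent{\bf Notation.} We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $k_1,k_2,k_3,\epsilon_0$. In limiting arguments $C$ may also depend on fixed compact sets and test functions. For $z\in\R^3$ let $\hat z=(z_1,z_2)$. We put $\langle x\rangle=(1+|x|^2)^{1/2}$, $x^\perp=(-x_2,x_1)$ and $\Sigma_\rho=B_{2\rho}\setminus B_\rho$. Norms without a domain are taken over $\R^2$.

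\section{Bubbling for the Oseen--Frank energy in dimension two}\label{sec-st}

\subsection{Stationary problem: the bubble and its linearization}

Let $\kappa=k_1-k_2>0$. Since $|u|=1$,
\begin{equation}\label{Wform}
W=\tfrac12a^{ij}(u)\,\pd_iu\cdot\pd_ju+\tfrac\kappa2(\div\hat u)^2,\qquad a(u)=k_2I+(k_3-k_2)\,\hat u\otimes\hat u .
\end{equation}
This formula defines a uniformly convex quadratic form $W(u,p)$ on all matrices $p$. A direct computation gives
\begin{equation}\label{divS}
\na\cdot S=f:=\tau\cdot\na u,\qquad \tr S=0.
\end{equation}
Put $D_j=(a^{1/2})^{ji}\pd_i$, $g(u)=\sqrt{\det a(u)}$ and
\[
\Psi(u)=A(u)\na u:=\big(D_1u-u\times D_2u,\ \sqrt\kappa\,\div\hat u\big).
\]
We extend the coefficient $A$ smoothly off the sphere. Expanding the square,
\begin{equation}\label{bog}
\WW:=\tfrac12|\Psi(u)|^2=W+g(u)\,u\cdot(\pd_1u\times\pd_2u).
\end{equation}
The last term is the pull-back of a $2$-form on $\mathbb S^2$. Therefore $\WW$ has the same molecular field and the same stress as $W$. In particular $|S|\lesssim|\Psi||\na u|$.

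Where $\hat u\ne0$, write $u=(\sin\vartheta\,n,\cos\vartheta)$ with $n=(\cos\Phi,\sin\Phi)$. Let $\pd_\parallel=n\cdot\na$ and $\pd_\perp=-n^\perp\cdot\na$. Up to constant factors and a rotation of $T_u\mathbb S^2$, the components of $\Psi$ are
\begin{equation}\label{comp}
\pd_\perp\vartheta+\nu\sin\vartheta\,\pd_\parallel\Phi,\qquad
\sin\vartheta\,\pd_\perp\Phi-\nu\,\pd_\parallel\vartheta,\qquad
\cos\vartheta\,\pd_\parallel\vartheta-\sin\vartheta\,\pd_\perp\Phi .
\end{equation}
Since $\nu>|\cos\vartheta|$, they are invertible linear combinations of
\begin{equation}\label{three}
\pd_\perp\Phi,\qquad\pd_\parallel\vartheta,\qquad\pd_\perp\vartheta+H(\vartheta)\,\pd_\parallel\Phi .
\end{equation}
These vanish for $U$, so $\Psi(U)=0$ and $\tau(U)=0$.

The equation \eqref{defU} shows that $\cot(\Theta/2)$ is a smooth odd function of $\rho$, and that $\Theta(1/\rho)=\pi-\Theta(\rho)$. Thus $U$ is smooth, and for some $\gamma>0$,
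\begin{equation}\label{decay}
|\na^j(U-\ee)|\le C_j\langle x\rangle^{-1-j},\qquad \hat U=\gamma\,\frac{x^\perp}{|x|^2}+O(|x|^{-3})\ \mbox{ as }|x|\to\infty .
\end{equation}
Let $Z_0=x\cdot\na U$, $Z_1=\pd_1U$ and $Z_2=\pd_2U$.

\begin{lemma}\label{lem-ker}
Let $0<R\le\infty$. If $z\in H^1_{loc}(B_R)$ satisfies $z\cdot U=0$ and $A(U)\na z+(A'(U)z)\na U=0$, then $z$ is a linear combination of $Z_0,Z_1,Z_2$.
\end{lemma}

\begin{proof}
On $B_R\setminus\{0\}$, let $\vartheta_1$ and $h$ be the variations of $\vartheta$ and $\Phi$ given by $z$. The linearization of \eqref{three} is
\[
h_\rho+\frac h\rho=0,\qquad \frac{\pd_\theta\vartheta_1}\rho=h\Theta',\qquad \pd_\rho\vartheta_1+\frac{H'(\Theta)\vartheta_1+H(\Theta)h_\theta}\rho=0.
\]
With $\vartheta_1=\rho\Theta'\,\zeta$, the last two equations become $\zeta_\theta=h$ and $\zeta_\rho=h_\theta/\rho$. The first gives $h=h_0(\theta)/\rho$, and then $\zeta_{\theta\rho}=\zeta_{\rho\theta}$ gives $h_0''+h_0=0$. Finally $h$ determines $\zeta$ up to a constant. So the solutions form a space of dimension at most three, and this space contains $Z_0,Z_1,Z_2$.
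\end{proof}

For $u=U_{\la,\xi}+w$ we use the notation
\[
y=\frac{x-\xi}\la,\qquad |w|_*^2=|\na w|^2+\la^{-2}\ly^{-3}|w|^2,\qquad
\E(\rho)=\int_{B_\rho(\xi)}|w|_*^2,\qquad m(\rho)=\fint_{B_\rho(\xi)}w .
\]
We call $m(\rho)$ the \emph{tilt} at scale $\rho$. Since $A(U)\na U=0$, we have $|\Psi(u)|\lesssim|\na w|+|w||\na U_{\la,\xi}|\lesssim|w|_*$. Comparing the means of $w$ on consecutive dyadic annuli gives, for $\rho\ge2\la$ and $\ell=\log(\rho/\la)$,
\begin{equation}\label{hardy}
|m(\rho)|^2\lesssim\ell\,\E(\rho),\qquad
\int_{B_\rho(\xi)}\frac{|w|^2}{\la^2\ly^{2}}\lesssim\ell^2\E(\rho),\qquad
\int_{B_\rho(\xi)}\frac{|w|^2}{\la^2\ly^{5/2}}\lesssim\E(\rho).
\end{equation}

Fix a nonzero function $0\le\chi_0\in C_c^\infty(B_1)$. A smooth map $u=U_{\la,\xi}+w$ into $\mathbb S^2$ is called \emph{admissible} if
\begin{equation}\label{adm}
\E(\infty)\le\delta_1^2,\qquad \int w(\xi+\la y)\cdot Z_i(y)\chi_0(y)\,dy=0\quad(i=0,1,2).
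\end{equation}
The small constant $\delta_1$ is fixed in the course of this section. Admissibility is invariant under translations and dilations.

\begin{lemma}\label{lem-coer}
If $\delta_1$ is small, every admissible map with $\xi=0$ satisfies
\[
\E(\rho)\lesssim\int_{B_{2\rho}}|\Psi(u)|^2+\int_{\Sigma_\rho}|w|_*^2\quad\mbox{ for }\rho\ge2\la .
\]
In particular $\E(\infty)\lesssim\int\WW$.
\end{lemma}

\begin{proof}
Take $\la=1$. If the claim fails, there are maps $u_n=U+w_n$ with $\|w_n\|_{\mathcal H}\to0$ and radii $\rho_n\ge2$ for which the right side is $o(\ve_n^2)$, where $\ve_n^2=\E(\rho_n)$. Let $z_n=w_n/\ve_n$.

Since $2U\cdot w_n=-|w_n|^2$, any local weak limit of $z_n$ satisfies the hypotheses of Lemma \ref{lem-ker}. By \eqref{adm} it vanishes. Rellich's theorem and the last inequality in \eqref{hardy} give
\begin{equation}\label{low}
\int_{B_{2\rho_n}}\langle x\rangle^{-3}|z_n|^2\to0 .
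\end{equation}
Now $A(u_n)\na w_n=\Psi(u_n)+O(|w_n||\na U|)$ and $u_n\cdot\na w_n=-w_n\cdot\na U$. Hence $A(u_n)\na z_n$ and $u_n\cdot\na z_n$ tend to zero in $L^2(B_{2\rho_n})$.

Let $\bar z_n$ be the mean of $z_n$ on $\Sigma_{\rho_n}$. Put $\tilde z_n=\eta_n(z_n-\bar z_n)$, where $\eta_n$ is a standard cut-off between $B_{\rho_n}$ and $B_{2\rho_n}$. By Poincar\'e's inequality $\|\na\tilde z_n\|_{L^2(\Sigma_{\rho_n})}\to0$. For any $\R^3$-valued $z$,
\[
|D_1z|^2+|D_2z|^2=|D_1z-u\times D_2z|^2+|u\cdot D_2z|^2-2g(u)\,u\cdot(\pd_1z\times\pd_2z).
\]
With $J(u)=g(u)u$, we conclude that
\[
\int_{B_{\rho_n}}|\na z_n|^2\lesssim o(1)+\Big|\int J(u_n)\cdot(\pd_1\tilde z_n\times\pd_2\tilde z_n)\Big| .
\]
Wente's inequality \cite{We,BC} states that $|\int\varphi\,\na a\cdot\na^\perp b|\le C\|\na\varphi\|_{L^2}\|\na a\|_{L^2}\|\na b\|_{L^2}$ for bounded $\varphi$ and compactly supported $a,b$. Since $\|\na(J(u_n)-J(U))\|_{L^2}\lesssim\|w_n\|_{\mathcal H}$, we may replace $J(u_n)$ by $J(U)$ at the cost of $o(1)$. After an integration by parts, the remaining integral is at most $C\int|\na U||\tilde z_n+\bar z_n||\na\tilde z_n|$. This tends to zero by \eqref{low}. Thus $\int_{B_{\rho_n}}|z_n|_*^2\to0$, although this integral equals $1$.

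The last assertion follows by letting $\rho\to\infty$.
\end{proof}

\subsection{Estimates in the neck region}

We begin with the usual small energy estimate; compare \cite[Lemma 3]{HX}.

\begin{lemma}\label{lem-H2}
If $u$ is smooth and $\|\na u\|_{L^2(B_{2s})}$ is small enough, then
\[
s\|\na^2u\|_{L^2(B_s)}+s^{1/2}\|\na u\|_{L^4(B_s)}+\osc_{B_s}u\lesssim\|\na u\|_{L^2(B_{2s})}+s\|\tau\|_{L^2(B_{2s})} .
\]
\end{lemma}

\begin{proof}
Multiply $\tau$ by $\eta^2\Delta u$, where $\eta$ is a cut-off. Because $u\cdot\Delta u=-|\na u|^2$, dropping the projection $\Pi_{u^\perp}$ costs only $C(|\na^2u|+|\na u|^2)|\na u|^2$. Two integrations by parts and the convexity of $W$ give
\[
\int\eta^2|\na^2u|^2\lesssim\int\big(\eta^2|\tau|^2+\eta^2|\na u|^4+|\na\eta|^2|\na u|^2\big).
\]
The quartic term is absorbed by Ladyzhenskaya's inequality. The rest is Sobolev embedding.
\end{proof}

For admissible maps this lemma applies on $B_{2s}(x)$ whenever $s\le c_0\max\{\la,|x-\xi|\}$, where $c_0\in(0,\frac18)$ is a fixed small constant.

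\begin{lemma}\label{lem-neck}
For $\alpha\in(0,1)$ there are $\delta_\alpha,C_\alpha>0$ such that the following holds. Let $u=U_{\la,0}+w$ be a smooth map into $\mathbb S^2$ with $\la\le1$, and suppose that
\[
\|\tau\|_{L^2(B_8)}+\|\na w\|_{L^2(B_8)}\le D\le\delta_\alpha .
\]
Put $\omega(\rho)=(\la/\rho)^\alpha+D\rho^\alpha$. Then for $\la\le\rho\le4$,
\[
\|\na u\|_{L^2(\Sigma_\rho)}+\rho^{-1}\big\||x|\na u\big\|_{L^2(B_\rho)}+\rho^{-1}\|\na u\|_{L^1(B_\rho)}\le C_\alpha\,\omega(\rho).
\]
\end{lemma}

\begin{proof}
Let $K$ be the maximum of $\|\na u\|_{L^2(\Sigma_\rho)}/\omega(\rho)$ on $[\la,4]$, attained at $\rho_*$. Since $\alpha<1$, dyadic summation bounds the other two terms by $C_\alpha(1+K)\omega(\rho)$. So it suffices to bound $K$.

Suppose that $D\to0$ and $K\to\infty$ along a sequence. As $\|\na u\|_{L^2(\Sigma_\rho)}\le C\la/\rho+D$, we have
\[
K\le C+\min\{\rho_*^{-\alpha},D(\rho_*/\la)^\alpha\}.
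\]
Hence $\rho_*\to0$, $\la/\rho_*\to0$ and $\ve:=K\omega(\rho_*)\to0$.

Consider $(u(\rho_*x)-u(\rho_*e_1))/\ve$. The $L^2$ norm of its gradient on $\Sigma_s$ is at most $\max\{s,1/s\}^\alpha$, with equality for $s=1$. Also $\rho_*\|\tau\|_{L^2(B_8)}\le\ve/K$. By Lemma \ref{lem-H2}, a subsequence converges in $H^1_{loc}$ and locally uniformly on $\R^2\setminus\{0\}$ to a nonconstant map $z$. This map takes values in $T_n\mathbb S^2$, where $n=\lim u(\rho_*e_1)$. Away from the origin it solves the Euler--Lagrange system $\LL_nz=0$ of $\int W(n,\na z)$, which is strongly elliptic with constant coefficients.

The bounds on annuli show that $z\in W^{1,1}_{loc}(\R^2)$. So $\LL_nz$ is the divergence of a locally integrable field and is supported at $0$. It is therefore a Dirac mass. Let $\Gamma_n$ be the fundamental matrix of $\LL_n$, whose gradient is homogeneous of degree $-1$. For a suitable vector $c$, the map $z-\Gamma_nc$ is an entire solution whose gradient tends to zero at infinity, so it is constant. Thus $\na z$ is homogeneous of degree $-1$, and $c':=x\cdot\na z$ is a constant vector.

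Let $\chi$ be a radial cut-off between $B_1$ and $B_2$, and let $\chi_*=\chi(\cdot/\rho_*)$. By \eqref{divS},
\[
\Big|\int S_{ij}x_i\pd_j\chi_*\Big|=\Big|\int\chi_*\,\tau\cdot(x\cdot\na u)\Big|\le C_\alpha D\rho_*\ve\le C_\alpha\ve^2/K .
\]
Dividing by $\ve^2$ and passing to the limit gives
\[
\int(c'\cdot W_{p_j}-Wx_j)\pd_j\chi=0,\qquad W=W(n,\na z).
\]
Let $W_0=\int_{\pd B_1}W$, and let $\mathbf c$ be the flux of $W_p$ through circles centered at $0$. The last identity reads $W_0=c'\cdot\mathbf c$. On the other hand, multiplying $\LL_nz=0$ by $z$ and integrating over $\{1<|x|<e\}$ gives $2W_0=c'\cdot\mathbf c$. Hence $W_0=0$ and $z$ is constant, a contradiction.
\end{proof}

From now on we require $2\delta_1\le\delta_{3/4}$.

\begin{lemma}\label{lem-cacc}
If $\delta_1$ is small, there is $K_0$ such that every admissible map with $\xi=0$ satisfies, for $\rho\ge K_0\la$,
\[
\E(\rho)\lesssim b^2+b\,|m(\rho)|,\qquad |m(\rho)|\lesssim b\log(\rho/\la),
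\]
where $b=b(\rho)=\|\na w\|_{L^2(B_{4\rho}\setminus B_\rho)}+\rho\|\tau\|_{L^2(B_{16\rho})}$.
\end{lemma}

\begin{proof}
The second inequality follows from the first and \eqref{hardy}. To prove the first, scale so that $\rho=\frac12$ and write $U$ for $U_{\la,0}$. If $\|\tau\|_{L^2(B_8)}>\delta_1$, then $\E(\rho)\le\delta_1^2\lesssim b^2$. Otherwise Lemma \ref{lem-neck} applies with $\alpha=\frac34$ and $D=2\delta_1$.

In that case $w$ is uniformly small on $B_2$. Indeed, let $K\ge2$. Lemma \ref{lem-H2} and interpolation between $L^2$ and $H^2$ give $|w|\le C_K\delta_1^{1/2}$ on $B_{K\la}\cap B_2$. On $B_2\setminus B_{K\la}$, the oscillations of $u$ and $U$ over dyadic annuli add up to at most $C(K^{-3/4}+\delta_1)$. Choosing $K$ and then $\delta_1$, we make $\|w\|_{L^\infty(B_2)}$ as small as we wish.

Let $\eta$ be a cut-off between $B_{2\rho}$ and $B_{4\rho}$, and let $w^\top=\Pi_{u^\perp}w=w-\frac12|w|^2u$. Since $A(u)-A'(u)w=A(U)+O(|w|^2)$ and $A(U)\na U=0$,
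\[
A(u)\na w^\top+(A'(u)w^\top)\na u=\Psi(u)+O(|w|\,|w|_*).
\]
The first variation of $\int\WW$ in the direction $\eta^2w^\top$ equals $-\int\eta^2\tau\cdot w$. Therefore
\[
\int\eta^2|\Psi|^2\lesssim\int_{B_{4\rho}}|\tau||w|+\frac1\rho\int_{\Sigma_{2\rho}}|\Psi||w|+\|w\|_{L^\infty(B_2)}\,\E(4\rho).
\]
Let $Y=\rho^{-1}\|w\|_{L^2(B_{4\rho})}$. By Poincar\'e's inequality, $Y\lesssim|m(\rho)|+b+\E(\rho)^{1/2}$. On $B_{4\rho}\setminus B_\rho$ we have $\|\Psi\|_{L^2}\lesssim b+(\la/\rho)Y$ and $\int|w|_*^2\lesssim b^2+(\la/\rho)Y^2$. Lemma \ref{lem-coer} now gives
\[
\E(\rho)\lesssim b^2+bY+\frac\la\rho Y^2+\|w\|_{L^\infty(B_2)}\,\E(\rho).
\]
By \eqref{hardy}, $Y^2\lesssim b^2+\E(\rho)\log(\rho/\la)$. For large $K_0$, all terms containing $\E(\rho)$ can be absorbed.
\end{proof}

This fixes $\delta_1$. The next estimate says that a bubble in a tilted field cannot be very small unless $\tau$ is large.

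\begin{prop}\label{prop-tilt}
Let $\sigma\in(0,1)$. For every admissible map and every $r\ge\la$,
\[
|m(r)|\le C_\sigma\Big(r\|\tau\|_{L^2(B_{8r}(\xi))}+\|\na w\|_{L^2(B_{8r}(\xi))}+(\la/r)^{1-\sigma}\Big).
\]
\end{prop}

\begin{proof}
Take $r=1$ and $\xi=0$, and let $D$ be the expression in parentheses. Since $|m|\le2$, we may assume that $D$ is small depending on $\sigma$. As $\la\le D^{1+\sigma}$, the radius $\rho_0=\la D^{-1-\sigma/2}$ is at most $D^{\sigma/2}$. Apply Lemma \ref{lem-neck} with $\alpha=\frac{4+\sigma}{4+2\sigma}$. Then $b(\rho_0)\le C_\sigma\omega(\rho_0)\le C_\sigma D^{1+\sigma/4}$, and Lemma \ref{lem-cacc} gives
\[
|m(\rho_0)|\le C_\sigma D^{1+\sigma/4}\log(1/D)\le C_\sigma D .
\]
For $\rho_0\le\rho\le1$ and $\rho/2\le\rho'\le\rho$ we have $|m(\rho)-m(\rho')|\lesssim\rho^{-1}\|\na w\|_{L^1(B_\rho)}\le C_\sigma\omega(\rho)$. Summing over dyadic $\rho$ gives $|m(1)-m(\rho_0)|\le C_\sigma(\omega(\rho_0)+D)$.
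\end{proof}

\subsection{Reduced equation in the outer region}

The linearization of $\tau$ at $\ee$ is the Lam\'e operator $\LL=k_1\na\div+k_2\na^\perp\curl$, acting on horizontal fields. Its fundamental matrix, normalized by $\LL\Gamma=\delta_0I$, is
\begin{equation}\label{kelvin}
\Gamma(x)=\beta_+\log|x|\,I+\beta_-\frac{x\otimes x}{|x|^2},\qquad\beta_\pm=\frac1{4\pi}\Big(\frac1{k_1}\pm\frac1{k_2}\Big).
\end{equation}
Seen from far away, an admissible map is the field of a point force and a dipole. Let $\gamma_0=2\pi k_2\gamma$.

\begin{lemma}\label{lem-red}
To each admissible map one can assign a vector $c\in\R^2$, invariant under translations and dilations, such that the following holds if $\xi=0$ and $\la\le\frac14$. For $\zeta\in C_c^2(B_1;\R^2)$,
\begin{equation}\label{red1}
\big|\langle\hat\tau-\LL\hat u+c\,\delta_0+\gamma_0\la\na^\perp\delta_0,\zeta\rangle\big|\lesssim\big(\la^{3/2}+\E(1)+\|w\|^2_{L^2(B_1)}\big)\|\zeta\|_{C^2}.
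\end{equation}
Moreover, with $L=\log(1/\la)$,
\begin{equation}\label{red2}
\Big|c-\frac{\hat m(1)}{\beta_+L}\Big|\lesssim\frac{\|\tau\|_{L^2(B_1)}+\E(1)^{1/2}}L+\E(1)+\la^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $U$ for $U_{\la,0}$. From \eqref{Wform},
\begin{equation}\label{struct}
\hat\tau=\LL\hat u+\pd_jF^j(u,\na u)+G(u,\na u),
\end{equation}
where
\[
F^j=(k_3-k_2)\sum_{i=1}^2u_iu_j\pd_i\hat u-\kappa(\div\hat u)u_j\hat u,\qquad
G=-\widehat{W_u}+(2W+W_u\cdot u)\hat u+\kappa(\div\hat u)\,\hat u\cdot\na\hat u .
\]
We use only the following features. The term $F$ is linear in $\na u$, with smooth coefficients that vanish to second order at $u=\ee$. The term $G$ is quadratic in $\na u$, with smooth coefficients that vanish at $u=\ee$.

Subtract the same identity for $U$. Let $G'$ be the derivative of $G$ at $(U,\na U)$ in the direction $(w,\na w)$. By \eqref{decay},
\begin{gather}
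\hat\tau-\LL\hat w=\div F_1+G'+G'',\label{weq}\\
|F_1|\lesssim(\ly^{-3/2}+|w|)|w|_*,\qquad|G'|\lesssim\la^{-1}\ly^{-5/2}|w|_*,\qquad|G''|\lesssim|w|_*^2 .\nonumber
\end{gather}
Define $c=-\int_{\R^2}G'$. The Cauchy--Schwarz inequality gives
\[
\int_{|x|>1}|G'|\lesssim\la^{3/2},\qquad\int_{B_1}\big(|x||G'|+\ly^{-3/2}|w|_*\big)\lesssim\la\,\E(1)^{1/2}.
\]
Also $\|\hat U-\gamma\la x^\perp/|x|^2\|_{L^1}\lesssim\la^2$ and $\LL(\gamma x^\perp/|x|^2)=\gamma_0\na^\perp\delta_0$. These bounds prove \eqref{red1}.

For \eqref{red2}, test \eqref{weq} with the matrix $\zeta=\chi\,(\Gamma*\varphi_\la)$. Here $\varphi_\la$ is a mollifier supported in $B_\la$, and $\chi$ is a cut-off between $B_{1/2}$ and $B_1$. Then $\LL\zeta=\varphi_\la I-\psi$, where $\psi$ is bounded, is supported in $\overline{B_1}$, and has integral $I$. Hence
\[
\int\hat w\,\LL\zeta=-\hat m(1)+O(\E(1)^{1/2}).
\]
On $B_1$ we have $\zeta=-\beta_+LI+O(\log(2+|y|))$ and $|\na\zeta|\lesssim\la^{-1}\ly^{-1}$. Moreover $|\zeta|\lesssim L$ and $\|\zeta\|_{L^2}\lesssim1$. Using \eqref{hardy}, we find
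\[
\int G'\zeta=\beta_+Lc+O\big(\E(1)^{1/2}+L\la^{3/2}\big),\qquad
\int\big(|F_1||\na\zeta|+|G''||\zeta|\big)\lesssim\E(1)^{1/2}+L\E(1).
\]
Finally $|\int\hat\tau\,\zeta|\lesssim\|\tau\|_{L^2(B_1)}$. Dividing by $\beta_+L$ gives \eqref{red2}.
\end{proof}

\section{Model problem: Stokes system with elastic forcing}\label{sec-SS}

The force $f=\tau\cdot\na u$ is bounded in $L^1$ by $\|\tau\|_{L^2}$. This just fails to control $v$ in $L^1_tL^\infty_x$. The neck estimate closes the gap.

\begin{prop}\label{prop-SS}
Let $(v,u)$ solve \eqref{LCF}, and suppose that $u(t)$ is admissible for $t_1\le t\le t_2$. Then
\[
\int_{t_1}^{t_2}\|v\|_{L^\infty}\,dt\lesssim\sqrt{t_2-t_1}\,\|v(t_1)\|_{L^2}+\int_{t_1}^{t_2}\big(\|\tau\|_{L^2}+\|v\|_{L^2}\|\na v\|_{L^2}\big)\,dt .
\]
\end{prop}

For a vector field $F$ and $\rho>0$, let $[F]_\rho$ be the supremum of $|\int F\cdot\varphi|$ over all $x_0$ and all $\varphi\in C^1_c(B_\rho(x_0))$ with $|\na\varphi|\le1/\rho$.

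\begin{lemma}\label{lem-force}
Every admissible map satisfies $\sum_{\rho\in2^{\mathbb Z}}[f]_\rho\lesssim\|\tau\|_{L^2}$.
\end{lemma}

\begin{proof}
By scaling we may assume $\xi=0$ and $\|\tau\|_{L^2}=\delta_1$. Since $f=\na\cdot S$ and $\|S\|_{L^1}\lesssim1$, we have $[f]_\rho\lesssim1/\rho$. It remains to prove that
\begin{equation}\label{frho}
[f]_\rho\lesssim\rho^{1/4}+\min\{\rho/\la,\la/\rho\}^{1/2}\quad\mbox{ for }\rho\le1 .
\end{equation}
When $\la\le1$, Lemma \ref{lem-neck} holds with $\omega(s)=(\la/s)^{3/4}+s^{3/4}$. Let $\varphi$ be a test function on $B_\rho(x_0)$, and let $s=\min\{1,\max\{\la,|x_0|\}\}$.

Suppose first that $\rho\le c_0s$. By Lemma \ref{lem-H2},
\[
\Big|\int f\cdot\varphi\Big|\lesssim\|\na u\|_{L^2(B_\rho(x_0))}\lesssim(\rho/s)^{1/2}\big(\|\na u\|_{L^2(B_{2c_0s}(x_0))}+s\big).
\]
If $\la>1$, this is $O(\rho^{1/2})$. If $\la\le1$, it is $O((\rho/s)^{1/2}\omega(s))$. Both bounds imply \eqref{frho}.

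Now suppose that $\rho>c_0s$. If $\rho\ge c_0$ or $\rho\le\la$, then \eqref{frho} follows from $\|f\|_{L^1}\lesssim1$. Otherwise $\la<\rho<c_0$ and $|x_0|<\rho/c_0$. Let $\chi$ be a cut-off between $B_{\sqrt\la}$ and $B_{2\sqrt\la}$. Then
\[
\Big|\int f\cdot\varphi(0)\chi\Big|\lesssim\la^{-1/2}\int_{\Sigma_{\sqrt\la}}|S|\lesssim\la^{-1/2}\omega(\sqrt\la)^2\lesssim\la^{1/4}.
\]
Let $\rho_-\le\rho_+$ be the two numbers $\rho$ and $\sqrt\la$. The function $\varphi-\varphi(0)\chi$ is bounded and supported in $B_{C\rho_+}$, and on $B_{\rho_-}$ it is at most $|x|/\rho_-$ in size. By Lemma \ref{lem-neck}, its contribution is $O(\omega(\rho_-)+\omega(\rho_+))$, which is $O((\la/\rho)^{3/4}+\rho^{3/4}+\la^{3/8})$. As $\la<\rho$, this proves \eqref{frho}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-SS}]
We have $[v\cdot\na v]_\rho\lesssim\min\{\rho^{-1}\|v\|_{L^2}^2,\rho^{1/2}\|v\|_{L^8}^2\}$. Summing and using the Gagliardo--Nirenberg inequality gives $\sum_\rho[v\cdot\na v]_\rho\lesssim\|v\|_{L^2}\|\na v\|_{L^2}$.

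Let $\mathbb P$ be the Leray projection, and let $\Delta_\rho$ be the Littlewood--Paley projection to frequencies of size $1/\rho$. The kernel $k$ of $\Delta_\rho e^{s\Delta}\mathbb P$ satisfies $|k|+\rho|\na k|\lesssim\rho^{-2}e^{-s/(C\rho^2)}\langle x/\rho\rangle^{-3}$. A partition of unity at scale $\rho$ therefore gives
\[
\|\Delta_\rho e^{s\Delta}\mathbb PF\|_{L^\infty}\lesssim\rho^{-2}e^{-s/(C\rho^2)}[F]_\rho .
\]
Insert this in Duhamel's formula with $F=v\cdot\na v+\epsilon_0f$, integrate in time and sum over $\rho$. The initial term is handled by $\|e^{s\Delta}v(t_1)\|_{L^\infty}\lesssim s^{-1/2}\|v(t_1)\|_{L^2}$.
\end{proof}

\section{Blow-up for the nematic liquid crystal flow}\label{sec-LCF}

In this section $(v,u)$ is a solution whose data satisfy \eqref{hyp}. The pressure is
\begin{equation}\label{press}
P=-\frac{x}{2\pi|x|^2}*(v\cdot\na v+\epsilon_0f).
\end{equation}
For a smooth function $\eta(x,t)$ with compact support in $x$, the equations and \eqref{bog} give
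\begin{multline}\label{lei}
\frac d{dt}\int\eta\big(\tfrac12|v|^2+\epsilon_0\WW\big)+\int\eta\big(|\na v|^2+\epsilon_0|\tau|^2\big)
=\int\pd_t\eta\,\big(\tfrac12|v|^2+\epsilon_0\WW\big)\\
+\int\pd_j\eta\,\Big(\big(\tfrac12|v|^2+P\big)v_j-v\cdot\pd_jv-\epsilon_0\WW_{p_j}\cdot(\tau-v\cdot\na u)\Big).
\end{multline}
By approximation we may also take $\eta\equiv1$.

\subsection{The parameter functions and the blow-up time}

\begin{prop}\label{prop-par}
If $\delta$ is small, then $u(t)=U_{\la(t),\xi(t)}+w(t)$ is admissible for all $t<T$, and
\begin{gather}
\sup_{t<T}\int\big(|v|^2+|w|_*^2\big)+\int_0^T\!\!\int\big(|\na v|^2+|\tau|^2\big)\lesssim(\delta\mu)^2,\label{en}\\
|\dot\la|+|\dot\xi-\bar v|\lesssim\|\tau\|_{L^2(B_\la(\xi))}+\|\na v\|_{L^2(B_\la(\xi))},\qquad\bar v=\fint_{B_\la(\xi)}v,\label{mod}\\
|\la(t)-\la(s)|+|\xi(t)-\xi(s)|+\int_s^t\|v\|_{L^\infty}\lesssim\delta\mu\sqrt{t-s}\quad\mbox{ for }s<t<T.\label{hold}
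\end{gather}
Furthermore $T<\infty$. As $t\to T$, $\la(t)\to0$ and $\xi(t)$ converges to a point $q$.
\end{prop}

\begin{proof}
The matrix $(\int Z_i\cdot Z_j\chi_0)$ is positive definite. By the implicit function theorem, $u_0$ is admissible with $|\la(0)-1|+|\xi(0)|+\E(\infty)^{1/2}\lesssim\delta\mu$. As long as $u(t)$ is admissible, \eqref{lei} with $\eta\equiv1$ and Lemma \ref{lem-coer} give \eqref{en}. This improves the first condition in \eqref{adm}. On each interval $[0,T']$ with $T'<T$, the parameters stay in a compact subset of $(0,\infty)\times\R^2$, because $\na u\in C([0,T'];L^2)$. So the decomposition extends to $[0,T)$.

Differentiating the orthogonality conditions, with $x=\xi+\la y$, gives
\[
\int\big((\dot\xi-\bar v+\dot\la y)\cdot\na_yu\big)\cdot Z_i\chi_0\,dy=\int\big((v-\bar v)\cdot\na_yu-\la\tau\big)\cdot Z_i\chi_0\,dy .
\]
The matrix on the left is a small perturbation of the one above. Together with Poincar\'e's inequality, this proves \eqref{mod}. Then \eqref{hold} follows from \eqref{en} and Proposition \ref{prop-SS}.

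Suppose that $T=\infty$. Since $v$ is divergence-free, $\frac d{dt}\|u-n_0\|_{L^2}\le\|\tau\|_{L^2}$. The dissipation is integrable in time, so $\|u(t)-n_0\|_{L^2}+\la(t)=o(\sqrt t)$. Hence the tilt $m(\sqrt t)$ at time $t$ tends to $n_0-\ee$. There are times $t\to\infty$ with $\sqrt t\,\|\tau(t)\|_{L^2}\to0$. Along them, Proposition \ref{prop-tilt} with $\sigma=\frac12$ gives $|n_0-\ee|\lesssim\delta\mu$. But \eqref{hyp} implies $|n_0-\ee|\ge\mu$. This is a contradiction for small $\delta$.

So $T<\infty$, and $\la,\xi$ have limits by \eqref{hold}. If the limit of $\la$ were positive, \eqref{en} would contradict \eqref{conc}.
\end{proof}

Decreasing $\delta$, we obtain from \eqref{hold}
\begin{equation}\label{loc}
\la(t)+|\xi(t)-q|\le\tfrac1{10}\sqrt{T-t},\qquad\sqrt T\gtrsim(\delta\mu)^{-1}.
\end{equation}

\subsection{Estimates of the orientation field}

For $r>0$ let $Q_r=B_r(q)\times(\max\{T-r^2,0\},T)$. Define
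\[
X(r)^2=\int_{Q_r}\Big(|\na v|^2+|\tau|^2+\frac{|v|^2+|w|_*^2}{r^2}\Big),\qquad\mm(r)=\fint_{Q_r}w,\qquad M(r)=|\mm(r)| .
\]
These quantities are invariant under the scaling
\begin{equation}\label{scal}
(v,u)\longmapsto(rv,u)(q+rx,\,T+r^2t).
\end{equation}
We have $X(r)\lesssim\delta\mu$, and $X(r)\le(R/r)X(R)$ for $r\le R$. Our goal is the following statement, which says that the tilt decays more slowly than any power and dominates all other quantities.

\begin{prop}\label{prop-pers}
If $\delta$ is small, then
\begin{equation}\label{slow}
X(R)\le(R/r)^{1/8}M(r)\quad\mbox{ for }r\le\sqrt T\mbox{ and }R\ge r.
\end{equation}
As $r\to0$,
\[
M(r)\to0,\qquad X(r)=o(M(r)),\qquad M(r)=r^{o(1)}.
\]
\end{prop}

\begin{lemma}\label{lem-el}
Let $r\le\sqrt T$ and $T-r^2\le t<T$. Then $\la(t)\lesssim rX(r)$ and
\begin{gather}
r^{-1}\|w(t)-\mm(r)\|_{L^2(B_r(q))}\lesssim X(r)+\|\na w(t)\|_{L^2(B_r(q))},\label{el1}\\
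|\mm(r')-\mm(r)|\le C_1X(r)\quad\mbox{ for }r/2\le r'\le r.\label{el2}
\end{gather}
If also $16r\le\sqrt T$, there is a function $d_r(t)$ with $\fint_{T-r^2}^Td_r^2\lesssim X(16r)^2$ such that
\begin{equation}\label{el3}
|m(r)-\mm(r)|\lesssim d_r(t),\qquad M(r)\le C_\sigma\big((\la(t)/r)^{1-\sigma}+d_r(t)\big)\quad\mbox{ for }\sigma\in(0,1).
\end{equation}
\end{lemma}

\begin{proof}
The bound on $\la$ follows from \eqref{mod}, \eqref{loc} and $\la(T)=0$. Let $\varphi_r$ be a mollifier at scale $r$ supported in $B_r(q)$. The equation for $u$ gives
\[
\Big|\frac d{dt}\int\varphi_ru\Big|\lesssim r^{-1}\|\tau\|_{L^2(B_r(q))}+r^{-2}\|v\|_{L^2(B_r(q))}.
\]
Also $|\int\varphi_r(U_{\la,\xi}-\ee)|\lesssim\la/r\lesssim X(r)$. So $\int\varphi_rw$ varies by $O(X(r))$ over the time interval, and Poincar\'e's inequality gives
\begin{equation}\label{el4}
\Big|\int\varphi_ru(t)-\ee-\mm(r)\Big|\lesssim X(r).
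\end{equation}
It also gives \eqref{el1}, and \eqref{el2} follows by averaging. For \eqref{el3}, take
\[
d_r=X(16r)+r\|\tau\|_{L^2(B_{16r}(q))}+\|\na w\|_{L^2(B_{16r}(q))}
\]
and use \eqref{el1} at scale $2r$, then \eqref{el2} and Proposition \ref{prop-tilt}.
\end{proof}

We shall also use that $1-u_3=\frac12|u-\ee|^2$, and likewise for $U$. This gives
\begin{equation}\label{vert}
|w_3|\lesssim|w|^2+|U_{\la,\xi}-\ee|^2 .
\end{equation}

The next lemma is the main step. It holds uniformly over all solutions that satisfy Proposition \ref{prop-par} and \eqref{loc}.

\begin{lemma}\label{lem-imp}
For each $\theta>0$ there is $\ve(\theta)>0$ with the following property. Suppose that $r\le\ve(\theta)\sqrt T$, that $0<M(r)\le\ve(\theta)$, and that $X(R)\le(R/r)^{1/8}M(r)$ for all $R\ge r$. Then $X(r)\le\theta M(r)$.
\end{lemma}

\begin{proof}
Suppose not, and rescale a sequence of counterexamples by \eqref{scal}. We obtain solutions on intervals $(-T_n,0)$ with $T_n\to\infty$, such that $M:=M(1)\to0$ and $X(R)\le R^{1/8}M$ for $R\ge1$. We omit the index $n$ and pass to subsequences freely. We shall show that $X(1)=o(M)$.

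Fix $R\geq1$. By Lemma \ref{lem-el}, $w/M$ and $v/M$ are bounded in $L^2_tH^1_x(Q_R)$, and $\tau/M$ is bounded in $L^2(Q_R)$. Call the weak limits $w_\infty,v_\infty,\tau_\infty$. By \eqref{mod} and \eqref{hold}, $\la/M\to\la_\infty$ and $\xi\to\xi_\infty$ locally uniformly on $(-\infty,0]$, and $\la_\infty(0)=0$. By \eqref{vert}, $w_\infty$ is horizontal.

\medskip
\noindent{\bf Step 1: $\la_\infty=0$.} By \eqref{decay}, $\hat u/M$ converges in distributions to
\[
z=\hat w_\infty+\gamma\la_\infty(t)\frac{(x-\xi_\infty(t))^\perp}{|x-\xi_\infty(t)|^2}.
\]
The term $v\cdot\na\hat u/M=\div(v\otimes\hat u)/M$ tends to zero, because $\hat u\to0$ in $L^2(Q_R)$. So $\pd_tz=\hat\tau_\infty\in L^2_{loc}$, and $z(t)-z(s)\in L^2_{loc}$ for almost all $s,t$. But $x^\perp/|x|^2$ is not square integrable near $0$. Hence $\la_\infty(t)=\la_\infty(s)$, and so $\la_\infty\equiv0$.

\medskip
\noindent{\bf Step 2: $w/M$ converges strongly to a constant.} Since $\la\to0$, \eqref{red2} shows that $c/M\to0$ in $L^1_{loc}(dt)$. By \eqref{red1}, rescaled to balls of any fixed radius, $\pd_tz=\LL z$ on $\R^2\times(-\infty,0)$. Interior estimates give
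\[
\sup_{Q_{R/2}}|\na z|^2\lesssim R^{-4}\int_{Q_R}|\na z|^2\le R^{-2+1/4}.
\]
Thus $z=\hat w_\infty$ is constant.

Next, $\pd_tu/M$ is bounded in $L^2_tL^1_x(Q_R)$, and $(U_{\la,\xi}-\ee)/M\to0$ in $L^\infty_tL^1_x(Q_R)$. So each spatial mollification of $w/M$ converges strongly. Together with the $L^2_tH^1_x$ bound, this shows that $w/M\to w_\infty$ in $L^2(Q_R)$.

\medskip
\noindent{\bf Step 3: $\int_{Q_R}|w|_*^2=o(M^2)$.} Fix $\rho\in(0,1)$. By Lemma \ref{lem-H2} and \eqref{decay}, $\na^2w/M$ is bounded in $L^2$ on the part of $Q_R$ where $|x-\xi(t)|>\rho/2$. Interpolation with Step 2 gives
\[
\int_{Q_R\cap\{|x-\xi(t)|>\rho\}}|w|_*^2=o(M^2).
\]
In Lemma \ref{lem-cacc} we therefore have $\|b(\rho)\|_{L^2(-R^2,0)}\le C_R\rho M+o(M)$. By Step 2, $\|m(\rho)\|_{L^2(-R^2,0)}\le C_RM+o(M)$. Here $C_R$ does not depend on $\rho$. Hence
\[
\limsup M^{-2}\int_{-R^2}^0\E(\rho)\,dt\le C_R\rho .
\]
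Letting $\rho\to0$ proves the claim.

\medskip
\noindent{\bf Step 4: $v/M\to0$ strongly.} By \eqref{en}, the $L^1$ norm of $v\cdot\na v+\epsilon_0f$ on any ball is bounded by a constant times $\|\na v\|_{L^2}+\|\tau\|_{L^2}$ on that ball. So \eqref{press} gives
\[
\|P\|_{L^2_tL^{3/2}_x(Q_R)}\lesssim R^{4/3}\sum_{j\ge0}\frac{X(2^jR)}{2^jR}\lesssim R^{1/3+1/8}M .
\]
Since $|S|\lesssim|w|_*|\na u|$, Step 3 shows that $S/M\to0$ in $L^1(Q_R)$. The same is true of $v\otimes v/M$. Hence $v_\infty$ solves the homogeneous Stokes system. Its pressure is harmonic in $x$, and it vanishes by the last estimate and the mean value property. So $v_\infty$ solves the heat equation with $\int_{Q_R}|v_\infty|^2\le R^{2+1/4}$, and thus $v_\infty=0$.

The equation bounds $\pd_tv/M$ in $L^2_tH^{-2}_x(Q_R)$. By the Aubin--Lions lemma, $v/M\to0$ in $L^2_tL^3_x(Q_R)$.

\medskip
\noindent{\bf Step 5: the dissipation.} Integrate \eqref{lei} with a cut-off $\eta$ between $Q_1$ and $Q_2$ whose spatial gradient is supported in $\Sigma_1$. By Steps 3 and 4, the integrals of $|v|^2$, $\WW$, $|P||v|$, $|v||\na v|$ and $|\WW_p||\tau|$ are $o(M^2)$.

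Two cubic terms remain. By Ladyzhenskaya's inequality and the bounds on $\|v\|_{L^2}$ and $\|\na u\|_{L^2}$,
\[
\int_{\Sigma_1}\big(|v|^3+|\WW_p||v||\na u|\big)\lesssim\big(\|v\|_{L^2(\Sigma_1)}+\||w|_*\|_{L^2(\Sigma_1)}\big)\big(\|v\|_{H^1(\Sigma_1)}+\|\na u\|_{H^1(\Sigma_1)}\big).
\]
In $L^2(-4,0)$ the first factor is $o(M)$. The second is $O(M)$ by \eqref{loc} and Lemma \ref{lem-H2}. Therefore $\int_{Q_1}(|\na v|^2+|\tau|^2)=o(M^2)$. With Steps 3 and 4 this gives $X(1)=o(M)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-pers}]
We first bound $M(\sqrt T)$ from below. By \eqref{loc}, at least half of $B_{\sqrt T}(q)$ lies outside $B_{1/\mu}$. There $|w(0)|\ge\mu-C\delta\mu$ by \eqref{hyp}. Thus \eqref{el1} at $t=0$ gives $M(\sqrt T)\ge\mu/2$.

Fix a small $\theta\le\frac18$ with $1-C_1\theta\ge2^{-1/8}$, and let $r_j=2^{-j}\sqrt T$. For small $\delta$ we have $X(R)\le\theta M(r_0)$ for all $R\ge r_0$. We claim that
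\begin{equation}\label{ind}
X(r_j)\le\theta M(r_j)\quad\mbox{ for all }j\ge0 .
\end{equation}
Suppose that this holds for all indices $i<j$. By \eqref{el2}, $M(r_i)\le2^{(j-i)/8}M(r_j)$, and so
\[
X(R)\le4\theta(R/r_j)^{1/8}M(r_j)\quad\mbox{ for }R\ge r_j .
\]
There are three cases. If $r_j>\ve(\theta)\sqrt T$, then $M(r_j)\ge\ve(\theta)^{1/8}\mu/2$, and \eqref{ind} follows from $X\lesssim\delta\mu$ when $\delta$ is small. If $M(r_j)>\ve(\theta)$, it follows in the same way. Otherwise it follows from Lemma \ref{lem-imp}.

From \eqref{ind} and \eqref{el2} we get $X(R)\le8\theta(R/r)^{1/8}M(r)$ for all $r\le\sqrt T$ and $R\ge r$. This includes \eqref{slow}.

Averaging \eqref{el3} with $\sigma=\frac12$ now gives
\[
M(r)\le C\sup_{t>T-r^2}(\la(t)/r)^{1/2}+C\theta M(r).
\]
We choose $\theta$ so that the last term is absorbed. The supremum tends to zero by \eqref{mod}, because the dissipation is integrable. Hence $M(r)\to0$. Lemma \ref{lem-imp} now applies for every $\theta>0$ once $r$ is small, so $X(r)=o(M(r))$. By \eqref{el2}, $M(r')/M(r)\to1$ uniformly for $r/2\le r'\le r$. This implies $M(r)=r^{o(1)}$.
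\end{proof}

Put $\Lambda(r)=r^{-3}\int_{T-r^2}^T\la\,dt$. We have $\Lambda(r)\lesssim X(r)\le M(r)$. In the other direction, \eqref{el3} and Jensen's inequality give $M(r)\le C_\sigma\Lambda(r)^{1-\sigma}$ for each $\sigma\in(0,1)$ and all small $r$. Thus
\begin{equation}\label{Lam}
\Lambda(r)=M(r)^{1+o(1)}=r^{o(1)}\quad\mbox{ as }r\to0 .
\end{equation}

\subsection{Estimates of the velocity field}

\begin{prop}\label{prop-v}
For every $\ve>0$ and all sufficiently small $r$,
\[
\int_{T-r^2}^T\|v(t)\|_{L^\infty(B_r(q))}\,dt\ge r^{1+\ve}.
\]
\end{prop}

\begin{proof}
Suppose that this fails along a sequence $\bar r\to0$. We omit the index and pass to subsequences freely.

\medskip
\noindent{\bf Step 1: choice of the scale.} Let $r_*=\bar r^{1+\ve/4}$. Choose $r\in(0,\sqrt T]$ to maximize $\Lambda(r)\min\{r/r_*,r_*/r\}^{1/8}$. Since $\Lambda$ is bounded, \eqref{Lam} gives $r=r_*^{1+o(1)}$. By maximality, $\Lambda(sr)\le\max\{s,1/s\}^{1/8}\Lambda(r)$ whenever $sr\le\sqrt T$.

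Rescale by \eqref{scal}, and set
\[
M=M(r),\qquad\Lambda=\Lambda(r),\qquad R=M^{-\sigma}.
\]
The absolute constant $\sigma\in(0,1)$ is chosen in Step 3. Since $M=r^{o(1)}$, we have $Rr\ll\bar r$. In the rescaled variables,
\begin{gather}
\int_{-R^2}^0\|v\|_{L^\infty(B_R)}\,dt\le\bar r^{1+\ve}/r\le M^{10},\label{vsmall}\\
\int_{-s^2}^0\la\,dt\le\Lambda s^3\max\{s,1/s\}^{1/8}\quad(0<s\le R),\qquad\int_{-1}^0\la\,dt=\Lambda .\label{lamgr}
\end{gather}
By \eqref{slow} and \eqref{el2}, $X(s)+M(s)\lesssim s^{1/8}M$ for $1\le s\le4R$. For each fixed $s$, Proposition \ref{prop-pers} gives $X(s)=o(M)$ and $\mm(s)=\mm(1)+o(M)$. From \eqref{mod} and \eqref{vsmall},
\begin{equation}\label{xismall}
\la(t)+|\xi(t)|\lesssim R^2M\quad\mbox{ for }-R^2<t<0 .
\end{equation}

\medskip
\noindent{\bf Step 2: the point force is almost constant.} By \eqref{vert} and \eqref{el1}, $\hat\mm(1)/M$ converges to a unit vector $\mathbf a\in\R^2$. Let $c(t)$ be the vector of Lemma \ref{lem-red}, and put $c_*=M/(\beta_+\log(1/M))$. We claim that
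\begin{equation}\label{cconv}
\int_{-s^2}^0|c|\,dt\lesssim c_*s^{9/4}\quad(1\le s\le R),\qquad c/c_*\to\mathbf a\ \mbox{ in }L^1_{loc}((-\infty,0]).
\end{equation}
Apply \eqref{red2} at scale $s$, where $L=\log(s/\la(t))$. For $-s^2<t<0$ we have $\la/s\lesssim s^{1/8}M$, so $L\gtrsim\log(1/M)$. The first bound in \eqref{cconv} then follows from \eqref{el1}.

Now fix $s$. By \eqref{red2} and the first part of \eqref{el3},
\[
c=\frac{\hat\mm(1)}{\beta_+L}+o(c_*)\quad\mbox{ in }L^1(-s^2,0).
\]
On this interval $\la\lesssim M$. By the second part of \eqref{el3}, for each $\sigma'>0$ the set of times at which $\la<M^{1+\sigma'}$ has measure $o(1)$. So $\log(1/M)/L$ is bounded and tends to $1$ in measure. This proves \eqref{cconv}.

\medskip
\noindent{\bf Step 3: linear decomposition.} Let $\mathcal K_t$ be the kernel of $e^{t\LL}$, and let $\mathcal G_t$ be the kernel of $e^{k_2t\Delta}$. Both are even in $x$. Their derivatives of order $j$ in $x$ and $l$ in $t$ are $O((|x|^2+t)^{-1-l-j/2})$.

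Let $\chi=\chi_1(x/R)\chi_2(t/R^2)$ be a cut-off between $Q_{R/2}$ and $Q_R$. In what follows $N$ denotes absolute constants that do not depend on $\sigma$. We apply \eqref{red1} at scale $2R$. Using \eqref{xismall} and \eqref{cconv} to move the sources from $\xi(t)$ to $0$, and \eqref{vsmall} to bound the drift, we obtain
\[
(\pd_t-\LL)(\chi\hat u)=-\chi(0,t)\big(c\,\delta_0+\gamma_0\la\na^\perp\delta_0\big)+[\pd_t-\LL,\chi]\hat u+\mathcal R,\qquad
\|\mathcal R\|_{L^1_tH^{-4}_x}\lesssim R^NM^{3/2}.
\]
By Duhamel's formula, $\chi\hat u=z^c+z^\la+z^{b}+z^e$, where
\[
z^c=-\int_{-\infty}^t\mathcal K_{t-s}(x)\,c(s)\chi(0,s)\,ds,\qquad
z^\la=-\gamma_0\int_{-\infty}^t\na^\perp\mathcal G_{t-s}(x)\,\la(s)\chi(0,s)\,ds .
\]
The parts $z^b$ and $z^e$ come from the commutator and from $\mathcal R$. Note that $z^c$ is even in $x$ and $z^\la$ is odd.

Fix a compact set $\mathcal C=\Omega\times I$ in $(\R^2\setminus\{0\})\times(-\infty,0)$. The commutator is supported outside $Q_{R/2}$. After moving its derivative onto the kernel, we get on $\mathcal C$
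\[
|\na^jz^b|\lesssim R^{-j}\fint_{Q_R}|\hat u|\lesssim R^{1/8-j}M\qquad(j=0,1,2).
\]
By Lemmas \ref{lem-H2} and \ref{lem-el},
\begin{equation}\label{H2C}
\|u-\ee\|_{L^2_tH^2_x(\mathcal C)}\lesssim M .
\end{equation}
On $\mathcal C$, the functions $z^c$ and $z^\la$ are $O(R^NM)$ together with two derivatives. Hence $\|z^e\|_{L^2_tH^2_x(\mathcal C)}\lesssim R^NM$. On the other hand $\|z^e\|_{L^\infty_tH^{-4}_x}\lesssim R^NM^{3/2}$. Since $\mathcal C$ is arbitrary, we may interpolate locally, and we find $\|\na z^e\|_{L^2(\mathcal C)}\lesssim R^NM^{1+1/12}$. Choose $\sigma=1/(24N)$. Then
\begin{equation}\label{dec}
\na\hat u=\na z^c+\na z^\la+O(M^{1+\sigma/2})\quad\mbox{ in }L^2(\mathcal C).
\end{equation}

\medskip
\noindent{\bf Step 4: the limits.} We have $\int_0^\infty\na\mathcal K_s\,ds=-\na\Gamma$. By \eqref{cconv} and the kernel bounds,
\begin{equation}\label{lim1}
\na z^c/c_*\to\na(\Gamma\mathbf a)\quad\mbox{ uniformly on }\mathcal C .
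\end{equation}
By \eqref{lamgr}, the measures $\Lambda^{-1}\la\,dt$ converge weakly to a measure $\varsigma\ge0$ on $(-\infty,0]$ with
\begin{equation}\label{meas}
\varsigma([-1,0])\ge1,\qquad\varsigma((-s^2,0])\le s^3\max\{s,1/s\}^{1/8}\quad\mbox{ for }s>0 .
\end{equation}
The kernel bounds then give, uniformly on $\mathcal C$,
\begin{equation}\label{lim2}
\na z^\la/\Lambda\to\na z_\infty,\qquad z_\infty=-\gamma_0\int_{s<t}\na^\perp\mathcal G_{t-s}(x)\,d\varsigma(s).
\end{equation}
The integral converges because $|\na\mathcal G_t(x)|\lesssim|x|t^{-2}$. The field $z_\infty$ is locally integrable, and it is smooth for $x\ne0$. There
\[
\LL z_\infty=\pd_tz_\infty=h(\rho,t)\,e_\theta
\]
for a scalar function $h$. Since $|h|\lesssim\int_{s<t}(\rho^2+t-s)^{-5/2}d\varsigma(s)$, we have $h\to0$ as $\rho\to\infty$.

\medskip
\noindent{\bf Step 5: the force on the fluid.} Let $Y$ be a smooth divergence-free field, even in $x$ and supported in $\mathcal C$. Testing the momentum equation with $Y$ and using \eqref{vsmall}, we get
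\[
\iint S(u):\na Y=O(M^{10}).
\]
For horizontal fields $z$, let $\mathcal B(z,z)$ be the stress of the constant coefficient density $W(\ee,\na z)$. Extend $\mathcal B$ to a symmetric bilinear form. Since $|\na u_3|\le|u-\ee||\na u|$,
\[
S(u)=\mathcal B(\hat u,\hat u)+O(|u-\ee||\na u|^2).
\]
The equation for $u$ and \eqref{vsmall} give $\|\pd_tu\|_{L^1_tL^2_x(\mathcal C)}\lesssim M$. With \eqref{H2C} this yields $\|u-\ee\|_{L^\infty_tL^2_x(\mathcal C)}\lesssim M$ and $\|\na u\|_{L^2_tL^4_x(\mathcal C)}\lesssim M$. So the cubic error contributes $O(M^3)$.

Now insert \eqref{dec}. The matrices $\mathcal B(z^c,z^c)$ and $\mathcal B(z^\la,z^\la)$ are even in $x$, while $\na Y$ is odd. These two terms therefore integrate to zero exactly, and we are left with
\[
\iint\mathcal B(z^c,z^\la):\na Y=O(M^{2+\sigma/2}).
\]
By \eqref{Lam}, $c_*\Lambda=M^{2+o(1)}$. Dividing by $c_*\Lambda$ and using \eqref{lim1} and \eqref{lim2}, we obtain
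\[
\iint\mathcal B(\Gamma\mathbf a,z_\infty):\na Y=0 .
\]
For odd $Y$ this identity holds by parity. So it holds for all divergence-free test fields supported away from $x=0$.

Polarizing \eqref{divS} gives $2\na\cdot\mathcal B(z,z')=\LL z\cdot\na z'+\LL z'\cdot\na z$. Moreover $\LL(\Gamma\mathbf a)=0$ for $x\ne0$. Hence the $1$-form $h\,e_\theta\cdot d(\Gamma\mathbf a)$ is closed on $\R^2\setminus\{0\}$ for each $t<0$.

\medskip
\noindent{\bf Step 6: this force is not a gradient.} Rotate the axes so that $\mathbf a=e_1$. By \eqref{kelvin}, $\Gamma\mathbf a=\beta_+\log\rho\,e_1+\beta_-\cos\theta\,e_\rho$. The form is therefore
\[
h\Big(-\beta_+\sin\theta\,\frac{d\rho}\rho+\beta_-\cos\theta\,d\theta\Big).
\]
Since $\beta_-<0$, it is closed exactly when
\begin{equation}\label{ode}
|\beta_-|\,\rho\,\pd_\rho h=\beta_+h .
\end{equation}
Every nonzero solution of \eqref{ode} grows as $\rho\to\infty$. Hence $h=0$, and $z_\infty$ does not depend on $t$.

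But $(\pd_t-\LL)z_\infty=-\gamma_0\,\varsigma\otimes\na^\perp\delta_0$ on $\R^2\times(-\infty,0)$. So $\varsigma$ is a multiple of Lebesgue measure on $(-\infty,0)$. Letting $s\to0$ in \eqref{meas} shows that this multiple is zero and that $\varsigma(\{0\})=0$. This contradicts $\varsigma([-1,0])\ge1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}\label{sec-proof}

Let $k_1>k_2$. Proposition \ref{prop-par} gives $T<\infty$, the decomposition of $u$, and the upper bound in \eqref{main}. The lower bound is Proposition \ref{prop-v}, and the estimate for the mean of $\la$ is \eqref{Lam}.

By \eqref{en} and \eqref{hold}, $\pd_tu\in L^1(0,T;L^2)$. So $u(\cdot,T)$ exists as a limit in $L^2_{loc}$. By \eqref{el4} and Proposition \ref{prop-pers},
\[
\Big|\int\varphi_ru(\cdot,T)-\ee\Big|=(1+o(1))M(r).
\]
This tends to zero more slowly than any power of $r$, which rules out H\"older continuity at $q$.

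\medskip

Now let $k_1<k_2$. We used the sign of $k_1-k_2$ only in the following four computations.

\smallskip
(i) In \eqref{Wform} and in the definition of $\Psi$, take $\kappa=k_2-k_1$ and $a=k_1I+(k_3-k_1)\hat u\otimes\hat u$, and replace $\div\hat u$ by
\[
u\cdot\curl u=u_3\curl\hat u+u_1\pd_2u_3-u_2\pd_1u_3 .
\]
Then $W$ is again uniformly convex in $p$, and \eqref{bog} holds.

\smallskip
(ii) The third component in \eqref{comp} becomes $\pd_\perp\vartheta+\sin\vartheta\cos\vartheta\,\pd_\parallel\Phi$. So \eqref{three} is replaced by
\[
\pd_\parallel\Phi,\qquad\pd_\perp\vartheta,\qquad\pd_\parallel\vartheta-H(\vartheta)\,\pd_\perp\Phi .
\]
These vanish for the map \eqref{defU} with $\mathbf t=e_\rho$. Their linearization is the same system as in the proof of Lemma \ref{lem-ker}. In \eqref{decay}, $x^\perp$ is replaced by $x$.

\smallskip
(iii) Use $u_3=1-\frac12|u-\ee|^2$ and $\na u_3=-(u-\ee)\cdot\na u$ to rewrite $u_3$ and $\na u_3$. Then \eqref{struct} holds with the same operator $\LL$, and $F,G$ have the stated vanishing properties. The dipole $\na^\perp\delta_0$ becomes $\na\delta_0$, with $\gamma_0=2\pi k_1\gamma$.

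\smallskip
(iv) In Proposition \ref{prop-v}, $\na^\perp\mathcal G$ becomes the gradient of the kernel of $e^{k_1t\Delta}$, and $\pd_tz_\infty=h\,e_\rho$. The form in Step 6 is now $h(\beta_+\cos\theta\,d\rho/\rho-\beta_-\sin\theta\,d\theta)$, with $\beta_->0$. It is closed exactly when \eqref{ode} holds.

\smallskip
All other arguments are unchanged.\qed

\medskip

We finish by exhibiting the data announced in Remark \ref{rmk}. Let $\mu$ be small. Let $\tilde U$ equal $U$ on $B_{\mu^{-2}}$ and $\ee$ outside $B_{2\mu^{-2}}$, with a standard interpolation in between. Let $\chi$ be smooth, equal to $0$ on $B_1$ and to $1$ outside $B_{1/\mu}$, with $|\na\chi|\lesssim(|x|\log(1/\mu))^{-1}$. Define $u_0(x)$ by rotating $\tilde U(x)$ about the $x_1$-axis through the angle $K\mu\chi(x)$, and let $v_0=0$.

By \eqref{decay}, if $K$ is a large constant, then $|u_0-U|\ge2\mu$ for $|x|\ge1/\mu$. Moreover
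\[
\|u_0-U\|_{\mathcal H}\lesssim\frac{K\mu}{\sqrt{\log(1/\mu)}}+\mu^2 .
\]
Hence \eqref{hyp} holds for all sufficiently small $\mu$.

\end{document}
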